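\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\scalprod}[2]{\langle{#1},{#2}\rangle}

\newtheorem{Le}{Lemma}
\newtheorem{St}[Le]{Proposition}
\newtheorem{Th}{Theorem}
\newtheorem{Cor}[Le]{Corollary}
\newtheorem{Rem}[Le]{Remark}

\begin{document}

\title{On Fourier multipliers with oscillating symbols in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find, up to a logarithmic factor and uniformly in~$k$ and~$d$, the largest~$L_p(\R^d)$ norm of a Fourier multiplier whose symbol is a contractive matrix polynomial of degree~$k$ in~$\xi/|\xi|$. This yields a dimension-free version of Mikhlin's theorem, bounds for the symbols~$e^{i\lambda\varphi(\xi/|\xi|)}$ with constants independent of~$d$, and a dimension-free bound for the Beurling--Ahlfors operator on differential forms.
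\end{abstract}

\section{Setting}
Let~$D=-i\nabla$, and let~$R=D/|D|$ be the vector of Riesz transforms on~$\R^d$. Problem~$4.2$ in Maz'ya's list~\cite{Mazya} asks how fast the~$L_p$ norm of~$A_\lambda=e^{i\lambda\varphi(R)}$ may grow when~$\varphi$ is a smooth real function on the sphere. Stolyarov~\cite{Stolyarov} proved that the sharp bound is~$c|\lambda|^{d|1/2-1/p|}$; see also~\cite{BK,Bulj}. The constant~$c$ depends on~$d$, and so does the number of derivatives of~$\varphi$ used in the proof. On the other hand, Stein~\cite{Stein83} showed that the norm of~$R$ itself is bounded independently of~$d$. We study a question that joins these two results.

\emph{How large can the~$L_p$ norm of a singular integral operator be if its symbol is bounded by one and is a polynomial of degree~$k$ on the sphere? The answer should be uniform in~$k$ and~$d$.}

Throughout,~$1<p<\infty$,~$p^*=\max(p,p')$, and~$\kappa=|1-2/p|$, so that~$p^*-1=\frac{1+\kappa}{1-\kappa}$. The values of our symbols are operators between finite-dimensional complex Hilbert spaces, and~$\|T\|_p$ is the norm of~$T$ between the corresponding vector-valued~$L_p$ spaces. No constant depends on these Hilbert spaces or, unless we say so, on~$d$. For~$k\geq1$, put
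\begin{gather*}
N_p(k,d)=\sup\Big\{\|P(R)\|_p\;\Big|\;\deg P\leq k,\ \ \|P(\omega)\|\leq 1\ \text{for all }\omega\in S^{d-1}\Big\},\\
G_p(k,d)=\prod_{j=0}^{\lfloor k/2\rfloor-1}\frac{(1+\kappa)d+4j}{(1-\kappa)d+4j}.
\end{gather*}
Passing to adjoints, we see that~$N_p=N_{p'}$.

\begin{St}\label{Example}
If~$d\geq2$, then~$N_p(k,d)\geq G_p(k,d)$.
\end{St}
Our main result says that this simple bound is almost exact.
\begin{Th}\label{Main}
There is a constant~$C_p$, depending on~$p$ only, such that for all~$k$ and~$d$
\begin{equation}\label{MainIneq}
N_p(k,d)\leq C_p\,G_p(k,d)\,\log^{3/2}\big(e\,G_p(k,d)\big).
\end{equation}
In particular,
\begin{equation}\label{Free}
(p^*-1)^{\lfloor k/2\rfloor}\leq\sup_d N_p(k,d)\leq C_p\,k^{3/2}(p^*-1)^{k/2}.
\end{equation}
\end{Th}
For fixed~$d$, the quantity~$G_p(k,d)$ is comparable to~$k^{d|1/2-1/p|}$, which is the growth in Maz'ya's problem. Thus~\eqref{MainIneq} describes the whole transition from this power growth to the exponential growth~\eqref{Free}. The next corollary is a dimension-free multiplier theorem with the optimal radius of analyticity.
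\begin{Cor}\label{Ball}
Let~$\varrho>\sqrt{p^*-1}$. If~$F$ is holomorphic and bounded by one in the ball~$\{\zeta\in\C^d\mid|\zeta|<\varrho\}$, then~$\|F(R)\|_p\leq C(p,\varrho)$. This is false for~$1<\varrho<\sqrt{p^*-1}$.
\end{Cor}
\begin{Cor}\label{Oscillating}
Let~$\varphi$ be a polynomial of degree at most~$\nu$ with real or Hermitian values, and let~$\|\varphi\|\leq1$ on the sphere. There is~$C=C(p,\nu)$ such that for~$|\lambda|\geq1$
\[
\|A_\lambda\|_p\leq C K^{|\frac12-\frac1p|}\log^{3/2}K,\qquad\text{where}\quad K=\Big(1+\frac{C|\lambda|}{d}\Big)^d\leq e^{C|\lambda|}.
\]
\end{Cor}
Exponential growth in~$\lambda$ does occur for a scalar quadratic phase, see Proposition~\ref{Scalar}. We also treat symbols that are not homogeneous. Let~$\Sigma_\eps=\{\xi+i\eta\in\C^d\mid|\eta|<\eps|\xi|\}$.
\begin{Th}\label{Mikhlin}
For every~$\eps\in(0,1)$ there are~$\delta>0$ and~$C$, depending on~$\eps$ only, with the following property. If~$m$ is holomorphic and bounded by one in~$\Sigma_\eps$, then~$\|m(D)\|_p\leq C$ whenever~$|1/2-1/p|\leq\delta$.
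\end{Th}
This is Mikhlin's condition imposed on all directional derivatives, with analytic growth of the constants. Neither analyticity nor the restriction on~$p$ can be dropped, even for scalar symbols (Remark~\ref{Necessity}).

Finally, let~$S$ be the Beurling--Ahlfors operator on differential forms in~$\R^d$. It equals~$1$ on exact forms and~$-1$ on coexact forms. Iwaniec and Martin~\cite{IM} conjectured that~$\|S\|_p=p^*-1$, and the weaker question of whether~$\|S\|_p$ is bounded in~$d$ is well known, see~\cite{BL,Hytonen}. The best earlier bound we know is~$(d/2+1)(p^*-1)$, from~\cite{Hytonen}. Since the symbol of~$S$ is a unitary quadratic polynomial, Theorem~\ref{Main} answers the weaker question. A separate short argument gives the right order in~$p$ as well.
\begin{St}\label{Beurling}
In every dimension,~$\|S\|_p\leq48(p^*-1)$.
\end{St}

Dimension-free bounds for the vector of all Riesz transforms of order~$k$ are due to Duoandikoetxea and Rubio de Francia~\cite{DR}. Such bounds control~$P(R)$ by a norm of the coefficient tensor of~$P$, which may exceed~$\sup\|P\|$ by a power of~$d$. We know of no earlier dimension-free bound in terms of~$\sup\|P\|$ even for scalar cubic polynomials. For radial symbols, dimension-free theorems come from semigroup theory~\cite{Stein70,Meda}, with the optimal sector found in~\cite{CD}. For~$d=2$, the quantity~$G_p$ appears in the study of powers of the complex Riesz transform~\cite{CDK}.

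Several things are not settled here. We do not obtain the constant conjectured in~\cite{IM}. For fixed~$d$, our bounds contain a logarithm that is absent from~\cite{Stolyarov}. The example behind Proposition~\ref{Example} is vector-valued; for scalar symbols we only know that the base of the exponential in~\eqref{Free} lies between~$(p^*-1)^{1/4}$ and~$(p^*-1)^{1/2}$.

Section~\ref{S2}, which contains the examples, is computational. The proof of Theorem~\ref{Main} uses two properties of~$P(D)$ only: it is local, and its~$L_2$ behavior is given by Plancherel's theorem. In Section~\ref{S3}, we show that a local operator followed by the heat flow obeys a sharp weighted estimate. In Section~\ref{S4}, we write~$P(R)$ as a superposition of such operators. Section~\ref{S5} contains the proofs of the corollaries and of Theorem~\ref{Mikhlin}, and Proposition~\ref{Beurling} is proved in the appendix.

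\section{Examples}\label{S2}
\begin{proof}[Proof of Proposition~\ref{Example}]
We may assume that~$p\leq 2$ and~$k$ is even. Let~$Y$ be the column formed by an orthonormal basis of the homogeneous harmonic polynomials of degree~$k$. The function~$|Y|$ is constant on the sphere, and we normalize it to be~$1$. Harmonicity gives~$Y(\nabla)[F(|x|^2)]=2^kF^{(k)}(|x|^2)Y(x)$. Hence, for~$x\neq0$,
\[
Y(\nabla)|x|^\sigma=\prod_{j=0}^{k-1}(\sigma-2j)\,Y(x)|x|^{\sigma-2k},\qquad
\Delta^{k/2}|x|^\sigma=\prod_{j=0}^{k/2-1}(\sigma-2j)(\sigma-2j-2+d)\,|x|^{\sigma-k}.
\]
Take~$\sigma=k-d/p+i\eps$ with~$\eps>0$, and put~$f_n(x)=|x|^\sigma\chi(\frac1n\log|x|)$, where~$\chi\in C_0^\infty(\R)$ is non-zero. The terms of~$Y(\nabla)f_n$ and~$\Delta^{k/2}f_n$ in which~$\chi$ is differentiated have~$L_p$ norms~$O(n^{1/p-1})$, while the main terms have order~$n^{1/p}$. Since~$Y(\nabla)f_n=Y(R)\Delta^{k/2}f_n$, we let~$n\to\infty$, then~$\eps\to0$, and obtain
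\[
\|Y(R)\|_p\geq\frac{\prod_{j=k/2}^{k-1}|k-d/p-2j|}{\prod_{j=0}^{k/2-1}|k+d/p'-2j-2|}=\prod_{j=0}^{k/2-1}\frac{d/p+2j}{d/p'+2j}=G_p(k,d).\qedhere
\]
\end{proof}
\begin{Rem}\label{Tensor}
Let~$p\leq2$ and let~$k$ be even. The Euclidean norm of the tensor~$\nabla^kf_n$ is at least the absolute value of the~$k$-th radial derivative of~$f_n$. So the same test functions show that the multiplier~$R^{\otimes k}$ with the symbol~$\omega^{\otimes k}$ satisfies
\[
\liminf_{d\to\infty}\|R^{\otimes k}\|_p\geq\lim_{d\to\infty}\frac{(d/p)^k}{(d/p)^{k/2}(d/p')^{k/2}}=(p^*-1)^{k/2}.
\]
\end{Rem}
\begin{St}\label{Scalar}
Let~$d=2n$ and~$\varphi(\omega)=|\omega'|^2-|\omega''|^2$, where~$\omega=(\omega',\omega'')\in\R^n\times\R^n$. Then
\[
\liminf_{n\to\infty}\|A_\lambda\|_p\geq e^{\theta|\lambda|},\qquad\theta=\frac{|p-2|}{2\sqrt{p-1}}.
\]
\end{St}
\begin{proof}
Let~$z=1\pm i\sqrt{p-1}$, and let~$f_n$ be the function~$\exp(-z|x'|^2-\bar z|x''|^2)$ normalized in~$L_p$. With respect to the probability measure~$|f_n|^pdx$, the variables~$|x'|^2/n$ and~$|x''|^2/n$ tend to~$1/(2p)$ in every~$L_r$,~$r<\infty$. Since~$-\Delta'f_n=(2nz-4z^2|x'|^2)f_n$, we get
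\[
-\tfrac1n\Delta'f_n=\mu f_n+o(1),\qquad-\tfrac1n\Delta''f_n=\bar\mu f_n+o(1)
\]
in~$L_p$, where
\[
\mu=2z-\frac{2z^2}{p}=\frac{4(p-1)\pm2i(p-2)\sqrt{p-1}}{p}.
\]
The operators~$\varphi(R)$ are bounded uniformly in~$n$ by Theorem~\ref{Main}, whose proof does not use the present proposition. As~$\varphi(R)\Delta=\Delta'-\Delta''$, it follows that~$\varphi(R)f_n=\frac{\mu-\bar\mu}{\mu+\bar\mu}f_n+o(1)$. The fraction equals~$i\theta$ or~$-i\theta$, depending on our choice of~$z$. Summing power series, we obtain~$\liminf\|F(\varphi(R))\|_p\geq|F(\pm i\theta)|$ for every entire function~$F$. It remains to take~$F(x)=e^{i\lambda x}$.
\end{proof}
Note that~$\theta+\sqrt{1+\theta^2}=\sqrt{p^*-1}$. If we take Chebyshev polynomials for~$F$, we get scalar symbols of degree~$k$ whose norms grow at least as a multiple of~$(p^*-1)^{k/4}$.
\begin{Rem}\label{Necessity}
For the phase above and~$\eps\leq1/2$, the symbol~$m_\lambda$ of~$A_\lambda$ extends to~$\Sigma_\eps$ and is bounded there by~$e^{C\eps|\lambda|}$, with an absolute~$C$. Therefore,~$\delta=O(\eps)$ is necessary in Theorem~\ref{Mikhlin}. Next, Cauchy's inequality gives~$|\partial_v^jm_\lambda(\xi)|\leq j!\,(2/\eps)^je^{C\eps|\lambda|}|\xi|^{-j}$ for unit vectors~$v$. Suppose that~$M_j>0$ and~$(M_j/j!)^{1/j}\to\infty$. Choosing~$C\eps<\theta$, we see that the conditions~$|\partial_v^jm(\xi)|\leq M_j|\xi|^{-j}$,~$j\geq0$, imply a dimension-free~$L_p$ bound for no~$p\neq2$.
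\end{Rem}

\section{Estimate with weights}\label{S3}
Let~$H_t=e^{t\Delta}$. In this section,~$w$ is a continuous function bounded above and below by positive constants. We fix~$0<\tau<\gamma<1$ and put
\[
c(v)=\int_v^\gamma\frac{\gamma-y}{y(1-y^2)}\,dy,\qquad w^*=\Big(\sup_{s>0}H_s\big[w^{1/\gamma}\big]\Big)^\gamma.
\]
The first lemma says that the heat flow replaces an arbitrary weight by one with controlled growth. It is a relative of Wang's dimension-free Harnack inequality~\cite{Wang} and of the hypercontractive estimates for the Hopf--Lax semigroup in~\cite{BGL,BBG}.
\begin{Le}\label{Weight}
For every~$a>0$ there is a bounded continuous positive function~$W$ such that
\begin{align}
\int|H_ag|^2w&\leq\int|g|^2W&&\text{for all }g\in L_2,\label{W1}\\
W(x)&\leq\exp\Big(d\,c(\tau)+\frac{\tau^2|x-y|^2}{2a(1-\tau^2)}\Big)\,w^*(y)&&\text{for all }x,y\in\R^d.\label{W2}
\end{align}
\end{Le}
\begin{proof}
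By dilation, we may assume~$a=\gamma-\tau$. For~$t\in(0,a]$, put
\[
v=\gamma-t,\qquad s=\frac{\gamma^2-v^2}{2v^2},\qquad\ell=\frac{t(1-v^2)}{2v^2},\qquad c=c(v).
\]
Denoting derivatives in~$t$ by dots, we have
\begin{equation}\label{Dots}
\dot s=\frac{\gamma^2}{v^3},\qquad\frac{\dot s}{\gamma}-\dot\ell=\frac{1+v^{-2}}{2},\qquad\dot c=\frac{t}{v(1-v^2)}.
\end{equation}
Let~$\Lambda(\cdot,t)=\log H_s[w^{1/\gamma}]$, so that~$\dot\Lambda=\dot s(\Delta\Lambda+|\nabla\Lambda|^2)$. Define
\begin{equation}\label{Psi}
\Psi(x,t)=d\,c+\min_y\Big(\gamma\Lambda(y,t)+\frac{|x-y|^2}{4\ell}\Big),\qquad W=e^{\Psi(\cdot,a)}.
\end{equation}
Then~\eqref{W2} holds by definition.

The function~$\Lambda+|y|^2/(4s)$ is convex in~$y$, being the logarithm of an integral of exponentials. Since~$s>\gamma\ell$, the expression minimized in~\eqref{Psi} is uniformly convex in~$y$. By the implicit function theorem,~$\Psi$ is smooth, and its derivatives are bounded while~$t$ stays away from zero. The function~$\Psi$ is bounded and tends to~$\log w$ pointwise as~$t\to0$.

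Let~$y$ be the minimizer for~$(x,t)$. Then~$\nabla\Psi(x)=\frac{x-y}{2\ell}=\gamma\nabla\Lambda(y)$, and, by~\eqref{Dots},
\[
\dot\Psi(x)=d\,\dot c+\gamma\dot\Lambda(y)-\dot\ell\,\frac{|x-y|^2}{4\ell^2}=d\,\dot c+\gamma\dot s\,\Delta\Lambda(y)+\frac{1+v^{-2}}{2}|\nabla\Psi(x)|^2.
\]
To estimate~$\Psi(x+z)$, we use the competitor~$y+\frac\gamma vz$:
\[
\Psi(x+z)\leq d\,c+\gamma\Lambda\Big(y+\frac\gamma vz\Big)+\frac{1}{4\ell}\Big|x-y-\frac tvz\Big|^2,
\]
with equality at~$z=0$. Comparing the Laplacians at~$z=0$, we get
\[
\Delta\Psi(x)\leq\frac{\gamma^3}{v^2}\Delta\Lambda(y)+\frac{d\cdot t}{1-v^2}=v\big(\gamma\dot s\,\Delta\Lambda(y)+d\,\dot c\big).
\]
Consequently,
\[
\dot\Psi\geq\frac1v\Delta\Psi+\frac{1+v^{-2}}{2}|\nabla\Psi|^2.
\]
Now let~$u=H_{a-t}|g|$. We integrate by parts and complete the square:
\begin{multline*}
\frac{\partial}{\partial t}\int u^2e^\Psi\geq\int e^\Psi\Big(-2u\Delta u+\frac{u^2}{v}\Delta\Psi+\frac{1+v^{-2}}{2}u^2|\nabla\Psi|^2\Big)\\
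=2\int e^\Psi\Big|\nabla u-\frac{v^{-1}-1}{2}\,u\nabla\Psi\Big|^2\geq0.
\end{multline*}
Thus,~$\int(H_a|g|)^2w\leq\int|g|^2W$. This implies~\eqref{W1}, because~$|H_ag|\leq H_a|g|$.
\end{proof}
\begin{Cor}\label{Local}
Let~$U$ be the convolution with an operator-valued distribution supported in the closed ball of radius~$\rho$ about the origin, and let~$\|U\|_2\leq1$. Then, for~$a>0$ and~$f\in L_2$,
\[
\|H_aUf\|_{L_2(w)}\leq\exp\Big(\frac{d\,c(\tau)}{2}+\frac{\tau^2\rho^2}{4a(1-\tau^2)}\Big)\|f\|_{L_2(w^*)}.
\]
\end{Cor}
\begin{proof}
Let~$V$ be~$w^*$ multiplied by the square of the constant above. By~\eqref{W2},~$W(x)\leq V(y)$ whenever~$|x-y|\leq\rho$. The function~$V$ is lower semicontinuous, so the set~$\{V\leq h\}$ is closed for each~$h>0$, and its closed~$\rho$-neighborhood misses~$\{W>h\}$. Hence~$Uf=U[f\mathbf 1_{\{V>h\}}]$ almost everywhere on~$\{W>h\}$, and
\[
\int_{\{W>h\}}|Uf|^2\leq\int_{\{V>h\}}|f|^2.
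\]
We integrate in~$h$ and apply~\eqref{W1} with~$g=Uf$.
\end{proof}

\section{Estimate for polynomial symbols}\label{S4}
Let~$\psi(y)=ye^{-y}$,~$Q_t=\psi(-t\Delta)$, and~$\mathcal Sf=(\int_0^\infty|Q_tf|^2\,\frac{dt}t)^{1/2}$. We need three facts on symmetric diffusion semigroups from~\cite[Chapter IV]{Stein70}. For~$1<r<\infty$ and~$u\in\R$,
\begin{equation}\label{Stein}
\Big\|\sup_{t>0}|H_tf|\Big\|_{L_r}\leq r'\|f\|_{L_r},\quad\|\mathcal Sf\|_{L_r}\leq C_r\|f\|_{L_r},\quad\|(-\Delta)^{iu}\|_r\leq C_re^{2|u|},
\end{equation}
where~$C_r$ depends on~$r$ only. The constant~$r'$ comes from Rota's theorem and Doob's inequality, and the last bound is the theorem on multipliers of Laplace transform type. The last two inequalities extend to Hilbert space valued functions by Gaussian randomization.

The next lemma turns a polynomial symbol into a local operator. This replaces the usual expansion into wave propagators from~\cite{CGT}. With~$J_k$ the Bessel function, put
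\[
\Phi_k(x)=k\int_0^xJ_k(y)\frac{dy}{y},\qquad\Xi_k(y)=\frac{1}{\Gamma(k/2)}\int_0^yu^{k/2-1}e^{-u}\,du.
\]
\begin{Le}\label{Bessel}
Let~$P$ be a homogeneous polynomial of degree~$k\geq1$ with~$\|P\|\leq1$ on the sphere. For~$\rho>0$, the kernel of~$U_\rho=P(R)\Phi_k(\rho|D|)$ is supported in the closed ball of radius~$\rho$, and~$\|U_\rho\|_2$ is bounded by an absolute constant. Moreover, for~$b>0$,
\begin{equation}\label{Superposition}
P(R)\,\Xi_k(b|D|^2)=\frac{1}{\Gamma(k/2+1)}\int_0^\infty U_{2\sqrt{bu}}\;u^{k/2}e^{-u}\,du.
\end{equation}
\end{Le}
\begin{proof}
The function~$\phi(z)=\Phi_k(z)/z^k$ is even and entire, and~$|\phi(z)|\leq C_ke^{|\operatorname{Im}z|}$ by Poisson's integral for~$J_k$. The symbol of~$U_\rho$ extends to~$\C^d$ as~$\rho^kP(\zeta)\phi(\rho\sqrt{\zeta\cdot\zeta})$. Since~$|\operatorname{Im}\sqrt{\zeta\cdot\zeta}|\leq|\operatorname{Im}\zeta|$, the claim on the support follows from the Paley--Wiener--Schwartz theorem. To get~\eqref{Superposition}, we integrate termwise the first of the series
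\[
\Phi_k(2\sqrt{uy})=\frac k2\sum_{j\geq0}\frac{(-1)^j(uy)^{k/2+j}}{(k/2+j)\,j!\,(k+j)!},\qquad\Xi_k(y)=\frac{1}{\Gamma(k/2)}\sum_{j\geq0}\frac{(-1)^jy^{k/2+j}}{(k/2+j)\,j!}.
\]
It remains to bound~$\Phi_k$ on~$\R$ uniformly in~$k$. Bessel's integral gives~$\frac kyJ_k(y)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(y\sin\vartheta-k\vartheta)}\cos\vartheta\,d\vartheta$, whence
\[
\Phi_k(x)=\frac{1}{2\pi i}\int_{-\pi}^\pi\big(e^{ix\sin\vartheta}-1\big)e^{-ik\vartheta}\cot\vartheta\,d\vartheta.
\]
A shift moves the pole at~$\pm\pi$ to the origin. So it suffices to bound
\[
\mathrm{p.v.}\int_{-1}^1e^{i(x\sin\vartheta-k\vartheta)}\,\frac{d\vartheta}{\vartheta}
\]
uniformly in real~$x$ and~$k$. Where~$|\vartheta|\leq|x|^{-1/3}$, replacing~$\sin\vartheta$ by~$\vartheta$ costs~$O(1)$ and leaves a Dirichlet integral. On the rest of the interval, the third derivative of the phase is at least~$|x|/2$ in absolute value, and the amplitude has size and variation~$O(|x|^{1/3})$. By van der Corput's lemma, this part is~$O(1)$ too.
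\end{proof}

We now record some properties of~$G_p$. Put
\[
\E_\kappa=\frac12\int_0^k\log\frac{(1+\kappa)d+2u}{(1-\kappa)d+2u}\,du,\qquad L=d\log\Big(1+\frac kd\Big)\geq\log2.
\]
The integrand is decreasing and lies between~$\kappa d/(d+u)$ and~$\kappa d/(d/p^*+u)$. Therefore,
\begin{equation}\label{GProp}
|\E_\kappa-\log G_p(k,d)|\leq\log(p^*-1),\qquad\frac{\kappa L}{2}\leq\E_\kappa\leq\frac{\kappa d}{2}\log\Big(1+\frac{p^*k}{d}\Big).
\end{equation}
Direct differentiation gives~$\partial\E_\kappa/\partial\kappa\leq L/(1-\kappa)$.

\begin{proof}[Proof of Theorem~\ref{Main}]
The case~$p=2$ is trivial, so by duality we may assume~$p>2$. By~\eqref{GProp}, it suffices to prove that
\begin{equation}\label{Goal}
\|P(R)\|_p\leq C_pL^{3/2}e^{\E_\kappa}.
\end{equation}
The even and odd parts of~$P$ are bounded by one on the sphere, where they agree with homogeneous polynomials of degrees~$k$ and~$k-1$, in some order. The right hand side of~\eqref{Goal} increases with~$k$, so we may assume that~$P$ is homogeneous of degree~$k$. Choose
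\[
\gamma=\kappa+\frac{1-\kappa}{4L},\qquad\tau=\frac{\gamma d}{d+2k}.
\]
Then~$1-\gamma\geq(1-\kappa)/2$, and so~$\E_\gamma\leq\E_\kappa+\frac12$. Also,~$k\tau\leq L$. The reason for this choice of~$\tau$ is the identity
\begin{equation}\label{Identity}
\frac{d\,c(\tau)}{2}+\frac k2\log\frac{1+\tau}{1-\tau}=\E_\gamma.
\end{equation}
To check it, we fix~$\gamma$ and regard~$k\geq0$ as a real variable. Both sides vanish at~$k=0$. The partial derivative of the left hand side in~$\tau$ is zero, because~$(\gamma-\tau)/\tau=2k/d$. Hence both sides have the derivative~$\frac12\log\frac{1+\tau}{1-\tau}$ in~$k$.

For~$t>0$, consider the operator
\[
M_t=H_{\tau t}\,P(R)\,\Xi_k\big((1-\tau)t|D|^2\big).
\]
We use~\eqref{Superposition} with~$b=(1-\tau)t$, and Corollary~\ref{Local} with~$a=\tau t$ and~$\rho^2=4bu$. For these values,~$\frac{\tau^2\rho^2}{4a(1-\tau^2)}=\frac{\tau u}{1+\tau}$. By Minkowski's inequality,
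\begin{equation}\label{SingleScale}
\|M_tf\|_{L_2(w)}\leq B\|f\|_{L_2(w^*)},
\end{equation}
where
\[
B=\frac{Ce^{d\,c(\tau)/2}}{\Gamma(k/2+1)}\int_0^\infty u^{k/2}e^{-\frac{u}{1+\tau}}\,du=Ce^{d\,c(\tau)/2}(1+\tau)^{k/2+1}
\]
and~$C$ is absolute. Since~$(w+\eps)^*\leq w^*+\eps$, inequality~\eqref{SingleScale} extends to non-negative continuous~$w$ with compact support. The exponent dual to~$p/2$ is~$1/\kappa$. The first inequality in~\eqref{Stein}, with~$r=\gamma/\kappa$, gives
\[
\|w^*\|_{L_{1/\kappa}}\leq\Big(\frac{\gamma}{\gamma-\kappa}\Big)^\gamma\|w\|_{L_{1/\kappa}}\leq\frac{4L}{1-\kappa}\|w\|_{L_{1/\kappa}}.
\]
Let~$f$ and~$g$ be Schwartz functions. We apply~\eqref{SingleScale} to~$Q_{t/k}f$, integrate in~$t$, and take the supremum over~$w$ with~$\|w\|_{L_{1/\kappa}}\leq1$. The result is
\begin{equation}\label{Square}
\Big\|\Big(\int_0^\infty|M_tQ_{t/k}f|^2\,\frac{dt}{t}\Big)^{1/2}\Big\|_{L_p}\leq C_pB\sqrt L\,\|\mathcal Sf\|_{L_p}.
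\end{equation}

By Plancherel's theorem and the homogeneity of the symbol,
\begin{equation}\label{Reproducing}
I\,\scalprod{P(R)f}{g}=\int_0^\infty\scalprod{M_tQ_{t/k}f}{Q_{t/k}g}\,\frac{dt}{t},
\end{equation}
where
\[
I=\frac1{k^2}\int_0^\infty\Xi_k\big((1-\tau)y\big)\,ye^{-\sigma y}\,dy,\qquad\sigma=\tau+\frac2k.
\]
We insert the definition of~$\Xi_k$, change the order of integration, and use the inequality~$\int_{y_0}^\infty ye^{-\sigma y}dy\geq y_0e^{-\sigma y_0}/\sigma$:
\begin{multline*}
I\geq\frac{1}{k^2\sigma(1-\tau)\Gamma(k/2)}\int_0^\infty u^{k/2}\exp\Big(-u\,\frac{1+2/k}{1-\tau}\Big)\,du\\
=\frac{(1-\tau)^{k/2}}{2(k\tau+2)(1+2/k)^{k/2+1}}\geq\frac{(1-\tau)^{k/2}}{CL}.
\end{multline*}
Combining this with~\eqref{Reproducing},~\eqref{Square}, and the square function bounds~\eqref{Stein} in~$L_p$ and~$L_{p'}$, we arrive at
\[
\|P(R)\|_p\leq C_pL^{3/2}e^{d\,c(\tau)/2}\Big(\frac{1+\tau}{1-\tau}\Big)^{k/2}.
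\]
By~\eqref{Identity}, this is~\eqref{Goal}. Finally,~\eqref{Free} follows from~\eqref{MainIneq} and Proposition~\ref{Example}, since~$G_p(k,d)$ increases to~$(p^*-1)^{\lfloor k/2\rfloor}$ as~$d\to\infty$.
\end{proof}

\section{Estimates for analytic symbols}\label{S5}
\begin{proof}[Proof of Corollary~\ref{Ball}]
By Cauchy's inequality, the homogeneous Taylor term of~$F$ of degree~$k$ is bounded by~$\varrho^{-k}$ on~$S^{d-1}$. It remains to sum the bounds~\eqref{Free}. For sharpness, take~$F(\zeta)=\varrho^{-k}\zeta^{\otimes k}$ if~$p<2$, or its transpose if~$p>2$, and use Remark~\ref{Tensor}.
\end{proof}
\begin{proof}[Proof of Corollary~\ref{Oscillating}]
We have
\[
e^{i\lambda\varphi}=J_0(\lambda)+2\sum_{n\geq1}i^nJ_n(\lambda)T_n(\varphi),\qquad|J_n(\lambda)|\leq\Big(\frac{e|\lambda|}{2n}\Big)^n,
\]
where~$T_n$ are the Chebyshev polynomials. The symbol~$T_n(\varphi)$ has degree at most~$n\nu$ and is bounded by one on the sphere. Let~$n_0=\lceil e|\lambda|(p^*)^{\nu/2}\rceil$. By~\eqref{Free}, the terms with~$n>n_0$ contribute at most~$C\sum2^{-n}(n\nu)^{3/2}$ to~$\|A_\lambda\|_p$. They are also uniformly small, so the other terms form a polynomial of degree at most~$n_0\nu$ that is bounded by~$3$ on the sphere. We estimate it by~\eqref{Goal} and~\eqref{GProp}.
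\end{proof}

For Theorem~\ref{Mikhlin}, we first treat homogeneous symbols. We use the classical summation of a Taylor series by means of a conformal map.
\begin{Le}\label{Shell}
Let~$F$ be holomorphic and bounded by one in the complex~$\sigma$-neighborhood of the shell~$\{\xi\in\R^d\mid1/2\leq|\xi|\leq1\}$. Then~$\|F(R)\|_p\leq C$ for~$|1/2-1/p|\leq\delta$, where~$C$ and~$\delta>0$ depend on~$\sigma$ only.
\end{Le}
\begin{proof}
It suffices to estimate the symbol~$F(\omega)\mathbf 1_{\{\omega\cdot e>0\}}$ for a unit vector~$e$. Let~$h$ map the unit disk conformally onto the~$\sigma/2$-neighborhood of~$[0,1]$ in~$\C$, with~$h(0)=0$. Let~$z_0=h^{-1}(1)$. Consider the expansion
\[
F\big(e+h(z)(\omega-e)\big)=\sum_{j\geq0}z^jP_j(\omega).
\]
Since~$h(0)=0$, each~$P_j$ is a polynomial of degree at most~$j$. For every~$\omega$ on the sphere, the left hand side is holomorphic and bounded by one in a disk~$|z|<1/A$, where~$A=A(\sigma)\geq1$. So~$\|P_j\|\leq A^j$ on the sphere. If~$\omega\cdot e>0$, then the segment~$[e,\omega]$ lies in the shell, and the left hand side is holomorphic and bounded by one in the whole unit disk. For such~$\omega$, we get~$\|P_j(\omega)\|\leq1$ and~$F(\omega)=\sum z_0^jP_j(\omega)$.

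Thus, the multiplier with the symbol~$P_j(\omega)\mathbf 1_{\{\omega\cdot e>0\}}$ is a contraction on~$L_2$. By~\eqref{Free} and the boundedness of the Hilbert transform, its norms on~$L_4$ and~$L_{4/3}$ are at most~$C(2A)^j$. By interpolation, its~$L_p$ norm is at most~$C(2A)^{4\delta j}$ when~$|1/2-1/p|\leq\delta\leq1/4$. We choose~$\delta$ so that~$(2A)^{4\delta}|z_0|<1$ and sum the series.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{Mikhlin}]
We separate the radial variable by the Mellin transform, as in~\cite{Meda}. Let~$\sigma=\eps/16$. For~$t>0$ and~$u\in\R$, put
\[
m_{t,u}(\zeta)=\frac1{2\pi}\int_0^\infty m\big(\sqrt{y/t}\,\zeta\big)\psi(y)y^{-iu}\,\frac{dy}{y}.
\]
The cone~$\Sigma_\eps$ contains the complex ball of radius~$\eps|\xi|/2$ about each real~$\xi\neq0$. Hence~$\sqrt{y/t}\,\zeta\in\Sigma_\eps$ whenever~$|\arg y|\leq\sigma$ and~$\zeta$ is in the~$\sigma$-neighborhood of the shell from Lemma~\ref{Shell}. Rotating the contour, we find that~$m_{t,u}$ is holomorphic and bounded by~$Ce^{-\sigma|u|}$ in that neighborhood. By Mellin inversion,
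\[
m(\xi)\psi(t|\xi|^2)=\int_\R m_{t,u}\Big(\frac{\xi}{|\xi|}\Big)\,(t|\xi|^2)^{iu}\,du.
\]
Since~$\int_0^\infty\psi^3(y)\frac{dy}y=\frac2{27}$, for Schwartz~$f$ and~$g$ we have
\[
\scalprod{m(D)f}{g}=\frac{27}{2}\int_\R\int_0^\infty t^{iu}\big\langle m_{t,u}(R)Q_t(-\Delta)^{iu}f,\,Q_tg\big\rangle\,\frac{dt}{t}\,du.
\]
Fix~$u$. Any finitely many of the symbols~$m_{t,u}$ form one block-diagonal symbol, to which Lemma~\ref{Shell} applies. Passing to the limit in Riemann sums, we bound the inner integral by
\[
Ce^{-\sigma|u|}\,\|\mathcal S(-\Delta)^{iu}f\|_{L_p}\|\mathcal Sg\|_{L_{p'}}.
\]
Interpolating~\eqref{Stein} between~$L_2$ and~$L_4$ or~$L_{4/3}$, we get~$\|(-\Delta)^{iu}\|_p\leq Ce^{8\delta|u|}$ and uniform bounds for~$\mathcal S$. The integral in~$u$ converges once we also require~$\delta\leq\sigma/16$.
\end{proof}

\section{Appendix}
Here we prove Proposition~\ref{Beurling}. The scheme is the heat extension method of~\cite{PV}; the dimension is removed by applying Plancherel's theorem after multiplication by a weight.

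Let~$\mathsf e(\xi)$ be exterior multiplication by~$\xi$. The symbol of~$S$ is
\[
\mathsf e(\omega)\mathsf e(\omega)^*-\mathsf e(\omega)^*\mathsf e(\omega)=B_2(\omega)^*B_1(\omega),\qquad B_1=\mathsf e^*-\mathsf e,\quad B_2=\mathsf e^*+\mathsf e.
\]
We use only that~$B_1$ and~$B_2$ are linear in~$\xi$ and satisfy~$\|B_j(\xi)\|\leq|\xi|$. By duality, assume~$p\geq2$, and put~$q=p'$. Let~$f$ and~$g$ be smooth and compactly supported, with~$\|f\|_{L_p}=\|g\|_{L_q}=1$. Set
\[
z_1=H_tf,\quad z_2=H_tg,\quad h=|f|^{p-1}+|g|,\quad V=\eps+H_th,\quad\sigma_1=2-q,\quad\sigma_2=q-2.
\]
Then~$|\sigma_j|\leq1$, and~$V^{\sigma_j}|z_j|^2\leq V^q$ by Jensen's inequality. With integration over~$\R^d\times(0,\infty)$, put
\[
X_j^2=\iint V^{\sigma_j}|\nabla z_j|^2,\qquad Z^2=\iint V^{q-2}|\nabla V|^2.
\]
Below,~$o(1)$ refers to~$\eps\to0$. Let~$M=\|h\|_{L_q}^q\leq2^q$. Differentiating~$\int(V^q-\eps^q)$ in~$t$, we obtain
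\[
Z^2\leq\frac{M}{q(q-1)}+o(1)\leq2(p-1)+o(1).
\]
Next, dropping the index~$j$,
\[
\frac{\partial}{\partial t}\int V^\sigma|z|^2=\int\Big(\sigma(1-\sigma)V^{\sigma-2}|\nabla V|^2|z|^2-2\nabla V^\sigma\cdot\nabla|z|^2-2V^\sigma|\nabla z|^2\Big).
\]
At~$t=0$, the integral on the left is at most~$M+o(1)$. Integration in~$t$ and the Cauchy--Schwarz inequality give~$2X^2\leq M+Z^2/4+4XZ+o(1)$, that is,~$(X-Z)^2\leq M/2+9Z^2/8+o(1)$. As~$M/2\leq2(p-1)$, we conclude that
\[
(X_j+Z)^2\leq\big(2+\sqrt{17/8}\big)^2\cdot2(p-1)+o(1)\leq24(p-1)+o(1).
\]
By the product rule,~$V^{\sigma/2}B(D)z=B(D)[V^{\sigma/2}z]-B(DV^{\sigma/2})z$. We estimate the first term by Plancherel's theorem and the second pointwise. With~$L_2$ norms over~$\R^d\times(0,\infty)$,
\[
\|V^{\sigma/2}B(D)z\|_{L_2}\leq\|\nabla(V^{\sigma/2}z)\|_{L_2}+\big\||\nabla V^{\sigma/2}|\,|z|\big\|_{L_2}\leq X+Z.
\]
Since~$\sigma_1+\sigma_2=0$, we finally obtain
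\[
|\scalprod{Sf}{g}|=2\Big|\iint\scalprod{B_1(D)z_1}{B_2(D)z_2}\Big|\leq2(X_1+Z)(X_2+Z)\leq48(p-1)+o(1).
\]

\begin{thebibliography}{99}
\bibitem{BBG} D.~Bakry, F.~Bolley, and I.~Gentil, \emph{Dimension dependent hypercontractivity for Gaussian kernels}, Probab. Theory Related Fields \textbf{154} (2012).
\bibitem{BL} R.~Ba\~nuelos and A.~Lindeman, \emph{A martingale study of the Beurling--Ahlfors transform in~$\R^n$}, J. Funct. Anal. \textbf{145} (1997).
\bibitem{BGL} S.~Bobkov, I.~Gentil, and M.~Ledoux, \emph{Hypercontractivity of Hamilton--Jacobi equations}, J. Math. Pures Appl. \textbf{80} (2001).
\bibitem{Bulj} A.~Bulj, \emph{Generic norm growth of powers of homogeneous unimodular Fourier multipliers}, arXiv:2308.10582.
\bibitem{BK} A.~Bulj and V.~Kova\v{c}, \emph{Asymptotic behavior of~$L^p$ estimates for a class of multipliers with homogeneous unimodular symbols}, arXiv:2203.04035.
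\bibitem{CD} A.~Carbonaro and O.~Dragi\v{c}evi\'c, \emph{Functional calculus for generators of symmetric contraction semigroups}, Duke Math. J. \textbf{166} (2017).
\bibitem{CDK} A.~Carbonaro, O.~Dragi\v{c}evi\'c, and V.~Kova\v{c}, \emph{Sharp~$L^p$ estimates of powers of the complex Riesz transform}, Math. Ann. \textbf{386} (2023).
\bibitem{CGT} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).
\bibitem{DR} J.~Duoandikoetxea and J.~L. Rubio de Francia, \emph{Estimations ind\'ependantes de la dimension pour les transform\'ees de Riesz}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{300} (1985).
\bibitem{Hytonen} T.~Hyt\"onen, \emph{On the norm of the Beurling--Ahlfors operator in several dimensions}, Canad. Math. Bull. \textbf{54} (2011).
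\bibitem{IM} T.~Iwaniec and G.~Martin, \emph{Quasiregular mappings in even dimensions}, Acta Math. \textbf{170} (1993).
\bibitem{Mazya} V.~Maz'ya, \emph{Seventy five (thousand) unsolved problems in analysis and partial differential equations}, Integral Equations Operator Theory \textbf{90} (2018).
\bibitem{Meda} S.~Meda, \emph{A general multiplier theorem}, Proc. Amer. Math. Soc. \textbf{110} (1990).
\bibitem{PV} S.~Petermichl and A.~Volberg, \emph{Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular}, Duke Math. J. \textbf{112} (2002).
\bibitem{Stein70} E.~M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Princeton University Press, 1970.
\bibitem{Stein83} E.~M. Stein, \emph{Some results in harmonic analysis in~$\R^n$, for~$n\to\infty$}, Bull. Amer. Math. Soc. \textbf{9} (1983).
\bibitem{Stolyarov} D.~Stolyarov, \emph{On Fourier multipliers with rapidly oscillating symbols}, arXiv:2203.04881.
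\bibitem{Wang} F.-Y.~Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields \textbf{109} (1997).
\end{thebibliography}

\end{document}
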